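\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\F}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Ow}{\mathcal{O}}
\newcommand{\Xc}{\mathfrak{X}}
\newcommand{\Gc}{\mathfrak{G}}
\newcommand{\A}{\mathbb{A}^1}
\newcommand{\Pl}{\mathbb{P}^1}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fl}{\overline{\mathbb{F}}_{\ell}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Cor}{\mathrm{cor}}
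\newcommand{\eps}{\varepsilon}

\title{Geometric local $\varepsilon$-factors on $p$-adic analytic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct local $\varepsilon$-factors for \'etale local systems on $p$-adic analytic curves, with coefficients of residue characteristic $\ell\neq p$. They are attached to the ends of the curve, which may be punctures or annuli, and they satisfy an induction formula. We prove a product formula for the determinant of the cohomology of every local system with finitely generated cohomology on a curve of finite type. It covers irregular singularities in any genus, and nearby cycles on arithmetic surfaces with arbitrary vertical ramification. The geometric local $\varepsilon$-factors of characteristic $p$ arise as the case of good reduction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

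\subsection{} Let $U$ be a smooth curve over a perfect field $k$ of characteristic $p$, with smooth compactification $X$, and let $\omega$ be a nowhere vanishing $1$-form on $U$. For a virtual $\ell$-adic local system $\F$ of rank $0$ on $U$, there is an equality of Galois characters
$$
\det R\Gamma_c(U_{\overline{k}},\F)^{-1}=\prod_{x\in X\setminus U}\eps_x(\F_x,\omega),
$$
in which each factor depends only on the local monodromy $\F_x$ and on the germ of $\omega$. For finite $k$ this is Laumon's product formula \cite{La} for the local constants of Langlands and Deligne \cite{De}. For perfect $k$ it is due to Guignard \cite{Gu}, with related results by Yasuda \cite{Ya}. Guignard defines $\eps_x(V,d\pi)$ by extending $V$ to $\Gm$, following Gabber and Katz, twisting by an Artin-Schreier sheaf, and taking the determinant of the cohomology.

\subsection{} We consider the same problem for analytic curves over a $p$-adic field. Two new phenomena occur. At a puncture, a local system may have infinite monodromy, and it then behaves like an irregular connection \cite{Ra98}. Moreover an end need not be a puncture. For example, the Milnor fibre at a closed point of an arithmetic surface has an annular end for each branch of the special fibre. The monodromy there is a representation of the Galois group of a two-dimensional local field, whose ramification may involve inseparable residue extensions.

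The Euler characteristic is known to be a sum of local terms in these situations, by work of Deligne and Kato \cite{Ka}, Huber \cite{Hu} and Ramero \cite{Ra98}, \cite{Ra05}. For the determinant, the closest earlier result is Ramero's (\cite{Ra07}, 3.4). Using local Fourier transforms, he proves an analogue of Laumon's formula for $\Fl$-local systems with bounded ramification on a Zariski open subset of the affine line. For algebraic sheaves in characteristic $0$, local factors built from Jacobi sums appear in \cite{Sa} and, modulo roots of unity, in \cite{Ta}. We know of no earlier result on the determinant for curves with annular ends. We treat here all curves of finite type, with local factors which depend on a differential form and not on a coordinate.

\subsection{\label{setting}} Let $K$ be a field of one of the following two kinds:
\begin{itemize}
\item[(A)] the completion of an algebraic extension of $W(k)[1/p]$ which contains $\mu_{p^\infty}$, where $k$ is any perfect field of characteristic $p$;
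\item[(B)] a finite extension of $\Q_p$, containing $\sqrt{-1}$ if $p=2$.
\end{itemize}
Let $C$ be its completed algebraic closure and $G_K$ its absolute Galois group. Let $\ell\neq p$ be a prime, and let $\Lambda$ be an artinian local ring with residue field $\Fl$. We denote by $\Xc(K)$ the group of continuous characters $G_K\to\Lambda^\times$, and we set
$$
\eps(Z,\F)=\det R\Gamma_c(Z_C,\F)^{-1}\in\Xc(K)
$$
whenever this complex is perfect. Local factors take their values in an abelian group $\Gc$ containing $\Xc(K)$. In case (A) we have $\Gc=\Xc(K)$, and the factors depend on the choice of an additive character, cf. \ref{log}. In case (B) the group $\Gc$ is defined in \ref{caseB}.

We first define factors $\eps_x(V,\omega)$ at closed points $x$ of algebraic curves over $K$, cf. \ref{algebraic}. In case (A) we use Guignard's formula, with Ramero's logarithm torsor in place of the Artin-Schreier torsor.

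\subsection{\label{circles}} A \emph{circle} is a germ of smooth $K$-analytic curve at a point $z$ of type $3$, with one of its two branches declared \emph{inner} and the other \emph{outer}. The basic example is the point $|t|=r$ of the affine line, for $r\notin p^{\Q}$. The local ring $\Ow_z$ is a henselian valued field. We denote by $G_z$ its absolute Galois group, and by $R^0(G_z)$ the subgroup of classes of rank $0$ in the Grothendieck group of its representations over $\Lambda$.

A \emph{model} of the circle is a connected smooth projective $K$-curve $X$, with an identification of the germ with a germ of $X^{\an}$, such that $X^{\an}\setminus\{z\}$ has two components and $K(X)$ contains the algebraic closure $K_z$ of $K$ in $\Ow_z$. The \emph{cap} $D$ of the model is the union of $z$ and of the outer component. Let $S$ be a finite set of closed points of $X$, let $\F$ be a virtual local system of rank $0$ on $X\setminus S$, and let $\omega$ be a nowhere vanishing algebraic $1$-form on $X\setminus S$. We set
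\begin{equation}\label{cap}
e(D,\F,\omega)=\eps(D\setminus S,\F)^{-1}\prod_{x\in S\cap D}\eps_x(\F_x,\omega).
\end{equation}

\begin{teo}[cf. \ref{proof1}]\label{main1} There is a unique rule which assigns an element $\eps_z(V,\omega)$ of $\Gc$ to each circle $z$, each $V$ in $R^0(G_z)$ and each non zero germ of $1$-form $\omega$ at $z$, and which satisfies:
\begin{itemize}
\item[$(i)$] $\eps_z(V,\omega)$ is a homomorphism in $V$, and is invariant under isomorphisms of triples $(z,V,\omega)$;
\item[$(ii)$] for each $V$ there is an integer $n\geq1$ such that $\eps_z(V,f^n\omega)=\eps_z(V,\omega)$ for all $\omega$ and all $f$ in $\Ow_z^\times$;
\item[$(iii)$] $\eps_z(\F_z,\omega)=e(D,\F,\omega)$ for every model and all $\F,\omega$ as in \ref{circles}.
\end{itemize}
This rule has the following further properties:
\begin{itemize}
\item[$(iv)$] for every finite morphism of circles $h:z'\to z$ and every $V$ in $R^0(G_{z'})$, we have $\eps_z(\Ind V,\omega)=\eps_{z'}(V,h^*\omega)$;
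\item[$(v)$] there is a bimultiplicative symbol, with values in $\Xc(K)$, such that $\eps_z(V,f\omega)=\langle\det V,f\rangle_z\,\eps_z(V,\omega)$;
\item[$(vi)$] it commutes with change of the coefficient ring;
\item[$(vii)$] if $\Lambda=\Fl$ and $\det V=1$, then $\eps_z(V,\omega)$ is a character of $G_K$, in case (B) as well.
\end{itemize}
\end{teo}

\subsection{\label{ends}} A smooth $K$-analytic curve $U$ is \emph{of finite type} if the complement of some compact subset is a finite disjoint union of connected open subsets $A_e$ of the following kind. Each $A_e$ becomes over $C$ a disjoint union of open annuli or punctured discs, and its closure is not compact and is obtained by adding one point. The indices $e$ are the \emph{ends} of $U$. A point of type $3$ on the skeleton of $A_e$ defines a circle, whose outer branch points towards $e$. Our main result is the following.

\begin{teo}[cf. \ref{proof2}]\label{main2} Let $U$ be a smooth $K$-analytic curve of finite type, and let $\omega$ be a nowhere vanishing analytic $1$-form on $U$. Let $\F$ be a $\Lambda$-local system of rank $r$ on $U$ such that $H^1_c(U_C,\F)$ is finitely generated. Then $R\Gamma_c(U_C,\F)$ is perfect. For each end $e$, the factor $\eps_z(\F_z-\Lambda^r,\omega)$ takes a constant value $\eps_e(\F,\omega)$ on the circles $z$ close enough to $e$, and we have
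$$
\eps(U,\F)=\eps(U,\Lambda)^r\prod_e\eps_e(\F,\omega).
$$
\end{teo}

The only hypothesis on $\F$ is the finiteness needed to define the left hand side. Each $\eps_e(\F,\omega)$ depends only on the germ of $(U,\F,\omega)$ at $e$. The formula passes to $\ell$-adic local systems by \ref{main1}$(vi)$. It gives in particular a version for determinants of the Deligne-Kato formula:

\begin{cor}[cf. \ref{proof3}]\label{milnor} In case (B), let $X$ be a smooth projective $K$-curve, and let $y$ be a closed point of a proper flat normal model of $X$ over $\Ow_K$. Let $\F$ be a local system of rank $r$ and $\omega$ a nowhere vanishing $1$-form, both on a dense open subset $U$ of $X$. Let $M\subset U^{\an}$ be the Milnor fibre, formed by the points which specialize to $y$. Then
$$
\eps(M,\F)=\eps(M,\Lambda)^r\prod_x\eps_x(\F_x-\Lambda^r,\omega)\prod_b\eps_b(\F,\omega),
$$
where $x$ runs over the points of $X\setminus U$ specializing to $y$, and $b$ over the branches at $y$ of the special fibre.
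\end{cor}

The cohomology of $M_C$ computes the nearby cycles at $y$ of the direct image of $\F$ on $X$ \cite{Be96}. No assumption is made on the ramification of $\F$ along the special fibre. When there is no such ramification, we recover Guignard's factors, cf. \ref{reduction}.

\subsection{} The main difficulty is that a circle has no canonical Gabber-Katz extension. We prove a weaker statement instead: every representation of $G_z$ extends to a cap after adding a direct summand which extends as well. The proof uses an integral induction theorem of Dress, because gluing requires actual isomorphisms, and not merely identities in a Grothendieck group. We then take (\ref{cap}) as a definition. Its independence of all choices and the product formula both come from gluing caps so as to obtain a projective curve. Compactification and patching are classical tools in this setting, cf. \cite{Ka}, \cite{Hu}, \cite{Ga}.

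Our results have limits. We do not treat analytic curves in equal characteristic, nor dyadic fields without $\sqrt{-1}$. We give no closed formula in rank $1$. In case (B), an individual factor is shown to be a character of $G_K$ only under the hypotheses of \ref{main1}$(vii)$.

\subsection{} Section \ref{S2} recalls the logarithm torsor. Section \ref{S3} treats closed points and algebraic curves. Section \ref{S4} contains the extension results. The factors of circles are constructed in Section \ref{S5}, and the main results are proved in Section \ref{S6}.

\subsection{Conventions and notation}\label{conv} Representations have open kernel and act on finite free $\Lambda$-modules. Local systems are locally constant \'etale sheaves of such modules. A virtual local system of rank $0$ is a formal difference $\F=\F^+-\F^-$ of local systems of the same rank. The ring $\Lambda$ is a union of finite subrings. Hence $\Lambda^\times$ is a torsion group, and near a compact set every local system is trivialized by a finite \'etale cover. We denote by $\Cor$ the corestriction, or transfer, of characters, so that $\det\Ind V=\Cor(\det V)$ if $V$ has rank $0$.

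Analytic spaces are those of Berkovich. Smooth curves are Hausdorff and without boundary. We use the following standard facts.
\begin{enumerate}
\item Cohomology with compact support satisfies base change, the projection formula and Poincar\'e duality, and it agrees with algebraic cohomology for algebraic sheaves (\cite{Be93}, \S5, \S7). Local systems on compact $C$-analytic spaces have perfect cohomology \cite{Be15}. The character $\eps(Z,\F)$ is multiplicative in short exact sequences, and in decompositions of $Z$ into an open subset and its complement.
\item A compact smooth analytic curve is the analytification of a smooth projective curve, and its finite covers are algebraic \cite{Be90}, \cite{Du}.
\item A point $z$ of type $3$ has exactly two branches, and finite morphisms of germs at such points are bijective on branches \cite{Du}. Finite \'etale covers of the germ correspond to finite \'etale $\Ow_z$-algebras (\cite{Be93}, 3.4). The field $\Ow_z\overline{K}$ has an algebraically closed residue field, and its value group is an extension of $\Z$ by $p^{\Q}$.
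\end{enumerate}

\section{The logarithm torsor}\label{S2}

We assume (A) from here to \ref{algebraic} included. The material of this section is essentially due to Ramero \cite{Ra98}.

\subsection{\label{log}} Fix an injective homomorphism $\psi:\mu_{p^\infty}\to\Lambda^\times$, and set $\varpi=\zeta-1$ for a primitive $p$-th root of unity $\zeta$. The equation $\log(y)=\varpi t$, with $|y-1|<1$, defines a $\mu_{p^\infty}$-torsor on the analytic affine line. We denote by $\Lc$ its pushout by $\psi$, and by $\Lc(f)$ the pullback of $\Lc$ by a function $f$. We denote by $\Kc_m(f)$ the Kummer sheaf defined by $\psi$ and by the $p^m$-th roots of $f$, extended by zero where $f$ vanishes.

\begin{lem}\label{Lprop} The sheaf $\Lc$ has the following properties.
\begin{itemize}
\item[$(i)$] We have $\Lc(f+g)\cong\Lc(f)\otimes\Lc(g)$, and $\Lc$ is trivial on the open unit disc.
\item[$(ii)$] On any bounded disc we have $\Lc\cong\Kc_m(1+p^m\varpi t)$ for $m$ large enough. On the closed unit disc, $\Lc$ lifts a non trivial Artin-Schreier sheaf $\Lc_0$.
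\item[$(iii)$] If $B$ is the affine line, or an open or closed disc containing the closed unit disc, then $R\Gamma_c(B,\Lc)=0$ over any complete algebraically closed extension of $K$.
\end{itemize}
\end{lem}

Indeed, the logarithm is a homomorphism, and $\exp(\varpi t)$ is a section of the torsor for $|t|<1$. This gives $(i)$. On a bounded disc and for $m$ large, the $p^m$-th roots of $\exp(p^m\varpi t)$ form a subtorsor, and the quotient $\exp(p^m\varpi t)/(1+p^m\varpi t)=1+O(p^{2m})$ is a $p^m$-th power. On the closed unit disc one can take $m=1$, and the equation $(1+\varpi x)^p=1+p\varpi t$ reduces to $x-x^p=t$. This gives $(ii)$.

If $B$ is a disc as in $(iii)$, the cover $y^{p^m}=1+p^m\varpi t$ of $B$ is a disjoint union of discs, permuted transitively by $\mu_{p^m}$. The one through $1$ contains the disc $|y-1|\leq|\varpi|$, hence contains $\mu_p$. Thus $\mu_p$ acts trivially on the cohomology of the cover, whose $\psi$-part therefore vanishes. The affine line is an increasing union of open discs, hence $(iii)$.

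\begin{lem}\label{vanish} Let $\Delta$ be the closed disc of radius $\rho$ around $0$. Let $Z$ be a closed analytic domain of the affine line, stable under translation by $\Delta$, and let $\F$ be a local system on $Z$. Assume that the pullbacks of $\F$ by the sum and by the projection $\Delta\times Z\to Z$ are isomorphic. Then $R\Gamma_c(Z,\F\otimes\Lc(st))=0$ for every $s$ with $|s|\rho\geq1$ in a complete algebraically closed extension of $K$.
\end{lem}

Indeed, pull back $\F\otimes\Lc(st)$ by the sum. The automorphism $(u,t)\mapsto(u,u+t)$ of $\Delta\times Z$ and the acyclicity of $\Delta$ show that this does not change the cohomology with compact support. But the pullback is also $\Lc(su)\boxtimes(\F\otimes\Lc(st))$, whose cohomology vanishes by \ref{Lprop}$(iii)$.

\section{Local $\varepsilon$-factors at closed points}\label{S3}

\subsection{\label{GK}} Let $x$ be a closed point of a smooth algebraic $K$-curve, with completed local field $E_x=K(x)((\pi))$ and Galois group $G_x$. Since the characteristic is $0$, a representation $V$ of $G_x$ extends uniquely to a local system $\widetilde{V}$ on $\mathbb{G}_{m,K(x)}$, with coordinate $\pi$. If $N$ kills its geometric monodromy, then
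\begin{equation}\label{scaling}
\widetilde{V}(w^N\pi)\cong\widetilde{V}(\pi)\quad\text{on }\Gm\times\Gm.
\end{equation}
Indeed, the two sides agree for $w=1$, and their geometric monodromy in the direction of $w$ is trivial. Note also that a $K(x)$-automorphism of $E_x$ tangent to the identity preserves the isomorphism class of $V$.

We show below that the complex $H(V)=R\Gamma_c(\mathbb{G}_{m,C},\widetilde{V}\otimes\Lc)$ of $G_{K(x)}$-modules is perfect, with Euler characteristic $-\rk(V)$. For $V$ in $R^0(G_x)$, we set
$$
\eps_x(V;\pi)=\eps(\mathbb{G}_{m,K(x)},\widetilde{V}\otimes\Lc)=\Cor(\det H(V))^{-1}\in\Xc(K).
$$

The next proof is Laumon's stationary phase argument \cite{La}, which Ramero carried over to analytic sheaves \cite{Ra98}, \cite{Ra07}. We give the details since we need artinian coefficients.

\begin{prop}\label{line} The assertion on $H(V)$ in \ref{GK} holds. Moreover, let $S$ be a finite set of closed points of $\A$, and let $\F$ be an algebraic virtual local system of rank $0$ on $\Pl\setminus S$. Then
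$$
\eps(\A\setminus S,\F)=\det(\F_\infty)^{-1}\prod_{x\in S}\eps_x(\F_x;t-t(x)).
$$
\end{prop}

Let first $\F$ be an actual local system of rank $r$, extended by zero on $S$. We study the complex $\Hc=R\pr_!(\F\otimes\Lc(st))$ on $\Gm^{\an}$, where $\pr:\A\times\Gm\to\Gm$ sends $(t,s)$ to $s$. Let $B$ be the open disc of radius $R$, where $R$ is so large that $B$ contains $S$ and that $\F$ is constant, with value $\F_\infty$, outside $B$.

\emph{The region $R^{-1}<|s|<R$.} The sheaf $\Lc(st)$ has no cohomology on $\A$ or on $B$, hence none on $\A\setminus B$. Thus $\Hc$ can be computed on $B$. On $B$ we may replace $\Lc(st)$ by $\Kc_m(1+p^m\varpi st)$, for $m$ large. This Kummer sheaf has no cohomology on $\A$ either, so the same argument gives
$$
\Hc\cong R\pr_!\left(\F\otimes\Kc_m(1+p^m\varpi st)\right).
$$
This is the cohomology of a tamely ramified algebraic family, whose singular points do not collide in our region. Since $R$ is arbitrarily large, $\Hc$ is perfect with locally constant cohomology on the whole of $\Gm^{\an}$.

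\emph{The region $0<|s|<R^{-1}$.} Here $\Lc(st)$ is trivial on $B$, so its cohomology on $\A\setminus B$ is $\Lambda(-1)[-1]$. The constant sheaf has no cohomology with compact support on $\A\setminus B$, so $R\Gamma_c(B_C,\F)=R\Gamma_c(\A_C,\F)$. We get a triangle
$$
R\Gamma_c(\A_C,\F)\to\Hc\to\F_\infty(-1)[-1]\to.
$$
Thus $\Hc$ has Euler characteristic $-r\deg(S)$, and $\det(\Hc)^{-1}$ is constant in this region, with value $\eps(\A\setminus S,\F)\det(\F_\infty(-1))$.

\emph{The region where $|s|$ is large.} Around each $x$ in $S$ choose a small open disc $B_x$ on which $\F$ is isomorphic to $\widetilde{\F}_x(\pi)$, where $\pi=t-t(x)$. Let $Z$ be the complement of these discs in $\A$. A small closed disc $\Delta$ acts on the compact space $Z\cup\{\infty\}$. The two pullbacks of $\F$ in \ref{vanish} agree along $\{0\}\times(Z\cup\{\infty\})$, hence on a neighbourhood of it, hence everywhere after shrinking $\Delta$. So $Z$ does not contribute to $\Hc$ for $|s|$ large. Lemma \ref{vanish} also applies to $\widetilde{\F}_x$ outside $B_x$, by (\ref{scaling}), since $1+u/\pi$ is an $N$-th power there for $u$ small. Consequently
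$$
\Hc\cong\bigoplus_{x\in S}R\pr_!\left(\mathbb{G}_{m,K(x)},\ \widetilde{\F}_x\otimes\Lc(s\pi)\otimes\Lc(st(x))\right).
$$
Put $s=w^N$, with $N$ sufficiently divisible, and replace $\pi$ by $w^{-N}\pi$. By (\ref{scaling}), the summand of index $x$ becomes the direct image from $K(x)$ to $K$ of $H(\F_x)\otimes\Lc(w^Nt(x))$.

We can now prove the first assertion, working over $K(x)$ or a finite extension of it. Taking $\F=\widetilde{V}(t/(1-t))$ shows that $H(V)$ is perfect. Next take for $\F$ a Kummer sheaf of order $m$, pulled back by a separable polynomial of degree $m$. The $m$ geometric summands then have the same Euler characteristic, which must be $-1$. The case of any $V$ follows by reduction to $\Fl$ and d\'evissage, since the geometric monodromy is cyclic.

Finally let $\F$ be virtual of rank $0$. The contributions of the sheaves $\Lc(w^Nt(x))$ to the determinant then cancel. As a local system of rank $1$ in the variable $w$, the inverse determinant of $\Hc$ is therefore constant near $0$ and near $\infty$, with respective values
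$$
\eps(\A\setminus S,\F)\det(\F_\infty)\qquad\text{and}\qquad\prod_{x\in S}\eps_x(\F_x;t-t(x)).
$$
It thus extends to the projective line, where it is algebraic and hence geometrically constant. So these two values are equal.

\subsection{\label{symbol}} For a character $\chi$ of $G_x$ and $f$ in $E_x^\times$, let $\langle\chi,f\rangle_x\in\Xc(K)$ be the corestriction of the residue of the cup product of $\chi$ with the Kummer class of $f$. We choose the sign so that $\langle\chi,f\rangle_x=\Cor(\chi)^{v(f)}$ for unramified $\chi$. This symbol is bimultiplicative and trivial on principal units. It satisfies the projection formula, and the reciprocity law $\prod_x\langle\chi,f\rangle_x=1$ on projective curves (\cite{Ro}, \S\S1--2).

Let $\varphi$ be a non constant element of $K(x)[[\pi]]$. Then $E_x$ is a finite extension of $K(x)((\varphi-\varphi(x)))$, and for $V$ in $R^0(G_x)$ we set
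$$
\eps_x(V;\varphi)=\eps(\Ind V;\varphi-\varphi(x)).
$$
By \ref{GK}, this depends only on the leading term of $\varphi-\varphi(x)$. If $V$ is unramified, then $H(\Ind V)=V\otimes H(\Ind\Lambda)$, and therefore
\begin{equation}\label{unram}
\eps_x(V;\varphi)=\Cor(\det V)^{1+v(d\varphi)}.
\end{equation}

Now let $X$ be a smooth projective curve, and $\F$ a virtual local system of rank $0$ on $X\setminus S$. Let $\varphi:X\to\Pl$ be a finite morphism whose poles are simple and lie outside $S$. We apply \ref{line} to $\varphi_*\F$, after removing $\varphi(S)$ and the critical values of $\varphi$. We then restore the removed points of $X\setminus S$ and use (\ref{unram}). This gives
\begin{equation}\label{phi}
\eps(X\setminus S,\F)=\prod_{x\in S}\eps_x(\F_x;\varphi)\prod_{x\notin S}\Cor(\det\F_x)^{v_x(d\varphi)}.
\end{equation}

\begin{prop}\label{change} We have $\eps_x(V;\varphi')=\langle\det V,d\varphi'/d\varphi\rangle_x\,\eps_x(V;\varphi)$.
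\end{prop}

As in \cite{Gu}, we prove this local statement by globalizing it. By corestriction we may assume $K(x)=K$. Let $x$ be the point $0$ of the projective line with coordinate $u$, let $S=\{0,1\}$, and let $\F=\widetilde{V}(u/(1-u))$. We may replace $\varphi$ and $\varphi'$ by rational functions with the same leading terms at $0$ and with simple poles, both of the form $(u-1)+O((u-1)^2)$ at $1$. Compare the two instances of (\ref{phi}). At every point other than $0$, the quotient of the local terms is $\langle\det\F,d\varphi'/d\varphi\rangle$. By reciprocity, the same holds at $0$.

For a non zero $1$-form $\omega$ over $E_x$, we can thus define
$$
\eps_x(V,\omega)=\langle\det V,\omega/d\varphi\rangle_x\,\eps_x(V;\varphi),
$$
independently of $\varphi$. This is a homomorphism in $V\in R^0(G_x)$.

\begin{teo}\label{algebraic} These factors have the following properties.
\begin{itemize}
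\item[$(a)$] We have $\eps_x(V,f\omega)=\langle\det V,f\rangle_x\,\eps_x(V,\omega)$.
\item[$(b)$] For a finite extension $E_{x'}/E_x$ and $V$ in $R^0(G_{x'})$, we have $\eps_x(\Ind V,\omega)=\eps_{x'}(V,\omega)$.
\item[$(c)$] If $V$ is unramified, then $\eps_x(V,\omega)=\Cor(\det V)^{1+v(\omega)}$. For any $V$ and any unramified representation $M$, we have $\eps_x(V\otimes M,\omega)=\eps_x(V,\omega)^{\rk(M)}$.
\item[$(d)$] Let $X$ be a smooth projective curve, and let $\F$ be a virtual local system of rank $0$ and $\omega$ a nowhere vanishing $1$-form, both on $X\setminus S$. Then $\eps(X\setminus S,\F)=\prod_{x\in S}\eps_x(\F_x,\omega)$.
\end{itemize}
\end{teo}

Indeed, $(a)$ is clear. For $(b)$, take for $\varphi$ a uniformizer of $E_x$ and use the projection formula. Assertion $(c)$ follows from (\ref{unram}), and from the equality $H(V\otimes M)=H(V)\otimes M$, where $H(V)$ has Euler characteristic $0$. Assertion $(d)$ follows from (\ref{phi}) and from the reciprocity law for $\omega/d\varphi$.

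\subsection{\label{caseB}} We now turn to case (B). For a finitely generated subfield $K_0$ of $K$, let $I(K_0)$ be the set of embeddings $\iota:K_0\to L$ of the following kind. The field $L$ is the completion of $W(\kappa)[1/q](\mu_{q^\infty})$, for a finite field $\kappa$ of any characteristic $q\neq\ell$, and it is equipped with choices as in \ref{log}. Thus $L$ is of kind (A) for the prime $q$. We set
$$
\Gc=\varinjlim_{K_0}\prod_{\iota\in I(K_0)}\Xc(L),
$$
with transition maps given by restriction of embeddings.

The natural map $\Xc(K)=\varinjlim\Xc(K_0)\to\Gc$ is injective. Indeed, a non trivial element of $\Xc(K_0)$ is unramified on some smooth $\Z[1/\ell]$-algebra with fraction field $K_0$. By Chebotarev's theorem, it is non trivial on the Frobenius element of some closed point, with residue field $\kappa$. This point lifts to an injective homomorphism into $W(\kappa)$, by a choice of algebraically independent \'etale coordinates. The resulting embedding $\iota$ detects the character, because $L$ has residue field $\kappa$.

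Let $(x,V,\omega)$ be a triple over $K$. Choose $\pi$, and replace $\omega$ by its leading term. The field $K(x)$, the local system $\widetilde{V}$ and the form $\omega$ then descend to some $K_0$. For each $\iota$, we extend scalars to $L$ and multiply the factors of the finitely many resulting points. This defines $\eps_x(V,\omega)\in\Gc$. Another choice of $\pi$ or of descent gives the same family after enlarging $K_0$. Each identity in \ref{algebraic} involves only data defined over some $K_0$, and can be checked for each $\iota$. Hence \emph{Theorem \ref{algebraic} holds in case (B) as well}. From now on $K$ is of either kind.

\begin{prop}\label{honest} If $\Lambda=\Fl$, then $\eps_x(V,\omega)$ and $\eps_x(\det V-1,\omega)$ have the same class in $\Gc/\Xc(K)$.
\end{prop}

By \ref{algebraic}, the class of $\eps_x(V,\omega)$ does not depend on $\omega$, and it vanishes for unramified $V$. Let $K'/K$ be finite, and let $\theta$ be in $H^0(K',\Lambda^\times(-1))$, written additively. It defines a Kummer character $\theta(\pi)$ of $K'((\pi))$. Let $\gamma_{K'}(\theta)$ be the class of the factor of $\theta(\pi)-1$. Applying \ref{algebraic}$(d)$ to $\theta_1(t)\theta_2(1-t)-1$ gives
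$$
\gamma_{K'}(\theta_1)+\gamma_{K'}(\theta_2)+\gamma_{K'}(-\theta_1-\theta_2)=0,
$$
so $\gamma_{K'}$ is additive. If $K'=K(a)$, the character $\Cor(\theta(t-a))$ of $K(t)$ ramifies only at $a$ and $\infty$, with residues $\theta$ and $-\Cor(\theta)$. So \ref{algebraic}$(d)$ also gives $\gamma_{K'}=\gamma_K\circ\Cor$.

By Clifford theory, an irreducible representation of $G_x$ is induced from some $\theta(\pi)\otimes M$ over $K'((\pi))$, with $M$ unramified. By $(b)$ and $(c)$, it contributes $\rk(M)\gamma_K(\Cor\,\theta)$ to the class. This is the image by $\gamma_K$ of the corestricted residue of its determinant, hence the result.

\section{Extensions to caps}\label{S4}

\begin{lem}\label{models} Every circle has a model. If $z'\to z$ is a finite morphism of circles and $X$ is a model of $z$, then this morphism extends to a finite morphism of models $X'\to X$, for which $z'$ is the only point above $z$. The cap of $X'$ is the inverse image of the cap of $X$.
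\end{lem}

We start with the second assertion. The curve $X\otimes_{K_z}K_{z'}$ has a single point above $z$, and its function field is dense in the local ring at that point. By Krasner's lemma, this function field has a finite extension which yields $\Ow_{z'}$ by extension of scalars to that local ring. Let $X'$ be the corresponding curve, so that $z'$ is its only point above $z$. Every component of the inverse image of $X^{\an}\setminus\{z\}$ has $z'$ in its closure. Since $z'$ has two branches, there are exactly two components. Thus $X'$ is a model with the stated cap.

For the first assertion, choose $t$ in $\Ow_z^\times$ with $|t|\notin p^{\Q}$. It defines a finite morphism from the germ $z$ to a germ of type $3$ on $\Pl_{K_z}$. The projective line is a model of the latter, and the second assertion applies.

\subsection{} Let $P_z\subset G_z$ be the wild inertia group of $\Ow_z\overline{K}$. It is a normal pro-$p$-subgroup, and $G_z/P_z$ is an extension of $G_{K_z}$ by $\prod_{q\neq p}\Z_q(1)$. For a finite morphism $z'\to z$ we have $P_{z'}=P_z\cap G_{z'}$. Moreover
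\begin{equation}\label{H2}
H^2(G_z/P_z,\Q_p/\Z_p)=H^2(G_{K_z},\Q_p/\Z_p)=0.
\end{equation}
In case (B) this follows from local duality. In case (A) the field $K_z$ is perfectoid, so that its Galois group has $p$-cohomological dimension at most $1$.

\begin{defi} A representation of $G_z$ is \emph{basic} if it has the form $\chi\otimes T$, where $\chi$ is a character of $p$-power order and $T$ is trivial on $P_z$. A short exact sequence is basic if its middle term is. A representation, or a short exact sequence, is \emph{elementary} if it is a direct sum of objects induced from basic ones along finite morphisms of circles.
\end{defi}

\begin{prop}\label{extension} Let $X$ be a model of $z$. Every elementary representation of $G_z$ is the germ of a local system on a dense open subscheme of $X$. Every elementary short exact sequence is the germ of a short exact sequence of such local systems.
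\end{prop}

By \ref{models} and by taking direct images, it is enough to treat basic objects. For the character $\chi$, we use a theorem of Saltman (\cite{Sal}, \S2, \S5): if $E$ is a valued field of characteristic $0$ and $E(\mu_{p^m})/E$ is cyclic, then every $\Z/p^m$-torsor over the completion of $E$ comes from $E$. The hypothesis holds for $E=K(X)$ by \ref{setting}. So $\chi$ extends.

It remains to realize $G_z/P_z$ as a Galois group over $K(X)$, since all its representations and their exact sequences will then extend. Choose $f$ in $K(X)$ whose absolute value generates the image of $|\Ow_z^\times|$ in the infinite cyclic group $|(\Ow_z\overline{K})^\times|/p^{\Q}$. This image has $p$-power index. Indeed, the maximal tame extension of $K$ is generated over the maximal unramified one by radicals, so adjoining it to $\Ow_z$ only adds values in $p^{\Q}$, and $\overline{K}$ is a pro-$p$-extension of it. Hence, for $m$ prime to $p$, the element $f$ generates $(\Ow_z\overline{K})^\times$ modulo $m$-th powers, and this quotient is cyclic of order $m$.

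The fixed field of $P_z$ is therefore $\Ow_z\overline{K}(f^{1/m},\,p\nmid m)$. The restriction map
$$
G_z/P_z\to\mathrm{Gal}\left(K(X)\overline{K}(f^{1/m},\,p\nmid m)/K(X)\right)
$$
is bijective on the Kummer parts. It is bijective on the constant parts, since $K_z$ is the field of constants of $X$. So it is an isomorphism.

\subsection{\label{dress}} Let us call a finite group \emph{good} if it has a normal $\ell$-subgroup with supersolvable quotient. Subquotients of good groups are good.

Dress's induction theorem (\cite{Dr}, \cite{Ben}, 5.6) concerns the Green ring of $\Z_\ell[\Gamma]$-lattices, for a finite group $\Gamma$. It states that this ring is additively generated by lattices induced from subgroups $H$ of the following kind: for some prime $q$, the group $H$ is an extension of a $q$-group by a group which is cyclic modulo a normal $\ell$-subgroup. Such subgroups are good. We apply this to the trivial lattice, use the Krull-Schmidt theorem, and extend scalars. We obtain an isomorphism
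\begin{equation}\label{AB}
\Lambda\oplus A\cong B
\end{equation}
of representations of $\Gamma$, where $A$ and $B$ are direct sums of representations induced from good subgroups.

\begin{prop}\label{devissage} If $G_z$ acts on $V$ through a good group, then $V$ is elementary, and so is every short exact sequence with middle term $V$.
\end{prop}

We use Blichfeldt's argument, by induction on the rank. Let $\Gamma$ and $P$ be the images of $G_z$ and $P_z$ in $\mathrm{GL}(V)$. Suppose first that $P$ consists of scalars. The corresponding character of $P_z$ is $G_z$-invariant. By (\ref{H2}), it extends to a character of $G_z$ of $p$-power order. Thus $V$ is basic.

Otherwise, note that $P$ embeds as a normal subgroup of a supersolvable quotient of $\Gamma$. So there is a subgroup $P'$ of $P$, normal in $\Gamma$, in which the scalars of $P$ have index $p$. It is abelian and does not consist of scalars. Since $p$ is invertible in $\Lambda$, the module $V$ is the direct sum of the eigenspaces of $P'$. These are free, of smaller rank, and permuted by $\Gamma$. Thus $V$ is a direct sum of representations induced from eigenspaces. Any short exact sequence with middle term $V$ decomposes accordingly, and the induction hypothesis applies.

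\begin{cor}\label{stable} For every representation $V$ of $G_z$, there is an elementary representation $V'$ such that $V\oplus V'$ is elementary. The same holds for short exact sequences.
\end{cor}

Indeed, let $\Gamma$ be the image of $G_z$ in $\mathrm{GL}(V)$, where $V$ is the middle term in the case of a sequence. Tensor with (\ref{AB}), and use $V\otimes\Ind_H^\Gamma M\cong\Ind_H^\Gamma(V\otimes M)$ together with \ref{devissage}.

\section{Local $\varepsilon$-factors of circles}\label{S5}

\subsection{\label{bordered}} A local system on a punctured neighbourhood of a rigid point $x$ of a smooth analytic curve is \emph{regular at $x$} if it is isomorphic near $x$ to $\widetilde{V}(\pi)$, for a local parameter $\pi$ and a representation $V$ of $G_x$. Such a $V$ is unique up to isomorphism, and we denote it by $\F_x$.

A \emph{bordered datum} $(W,S,\F,\omega)$ consists of the following.
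\begin{enumerate}
\item A relatively compact open subset $W$ of a smooth analytic curve, whose boundary $\partial W$ is a finite set of points of type $3$, each having exactly one branch in $W$. We take this branch as the inner one.
\item A finite set $S$ of rigid points of $W$.
\item A virtual local system $\F=\F^+-\F^-$ of rank $0$, defined on the complement of $S$ in a neighbourhood of $\overline{W}$, with $\F^\pm$ regular along $S$.
\item A meromorphic $1$-form $\omega$ on that neighbourhood, with no zero or pole outside $S$.
\end{enumerate}
By \ref{algebraic}$(c)$, enlarging $S$ changes neither (\ref{cap}) nor the quantity
$$
\delta(W,\F,\omega)=\eps(W\setminus S,\F)\prod_{x\in S}\eps_x(\F_x,\omega)^{-1}.
$$

\begin{prop}\label{gluing} Let $(W,S,\F,\omega)$ be a bordered datum, with $\partial W=\{z_1,\dots,z_d\}$. For each $i$, let $X_i$ be a model of $z_i$, with cap $D_i$. Let $\F_i^\pm$ be local systems on a dense open subscheme of $X_i$, whose germs at $z_i$ are isomorphic to those of $\F^\pm$. Let $n\geq1$ kill $\det\F$ and all the $\det\F_i$. Let $\omega_i$ be a non zero rational $1$-form on $X_i$ such that $\omega_i/\omega$ is an $n$-th power in $\Ow_{z_i}$. Then
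$$
\delta(W,\F,\omega)=\prod_{i=1}^d e(D_i,\F_i,\omega_i).
$$
\end{prop}

Choose small disjoint open neighbourhoods $A_i$ of the $z_i$, on which the isomorphisms of curves and of sheaves, and the $n$-th roots, are defined. We may assume that $A_i\setminus\{z_i\}$ has two components, namely $A_i\cap W$ and $A_i\cap(D_i\setminus\{z_i\})$. Glue $W\cup\bigcup_iA_i$ to the curves $A_i\cup D_i$ along the $A_i$. The result $Y$ is the disjoint union of $W$ and of the $D_i$. It is a smooth curve, Hausdorff and compact, so it is projective by \ref{conv}.

The sheaves $\F^\pm$ and $\F_i^\pm$ glue to local systems $\F_Y^\pm$ outside a finite set of rigid points, at which they are regular. They are thus trivialized by a finite cover of $Y$, and are algebraic.

The forms need not glue, but they do modulo $n$-th powers. Let $\omega_0$ be a rational $1$-form on $Y$, non zero on each component. The $\mu_n$-torsors of $n$-th roots of $\omega/\omega_0$ and of the $\omega_i/\omega_0$ glue along the $A_i$. The resulting torsor extends to a finite cover of $Y$, so it is algebraic. By Kummer theory, it is the torsor of $n$-th roots of a rational function $f$. Set $\omega_Y=f\omega_0$. At each closed point $x$ of $Y$, the form $\omega_Y$ differs by an $n$-th power in $E_x^\times$ from $\omega$ if $x$ is in $W$, and from $\omega_i$ if $x$ is in $D_i$. By \ref{algebraic}$(a)$, this difference does not affect $\eps_x$.

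We now apply \ref{algebraic}$(d)$ to $(Y,\F_Y,\omega_Y)$, with a large enough finite set $S'$ of closed points. We decompose the left hand side according to $Y=W\sqcup\bigsqcup_iD_i$, and obtain
$$
\eps(W\setminus S',\F)\prod_i\eps(D_i\setminus S',\F_i)=\prod_{x\in S'\cap W}\eps_x(\F_x,\omega)\prod_i\prod_{x\in S'\cap D_i}\eps_x(\F_{i,x},\omega_i).
$$
This is the required identity.

\subsection{\label{definition}} Let $z$ be a circle and $\omega$ a non zero germ of $1$-form at $z$. Let $V^+$ and $V^-$ be elementary representations of the same rank. Choose a model $X$ with cap $D$, extensions $\F^\pm$ of $V^\pm$ as in \ref{extension}, and an integer $n$ which kills $\det\F$. The $n$-th powers are open in $\Ow_z^\times$, and $K(X)$ is dense in $\Ow_z$. So there is a non zero rational form $\omega'$ on $X$ such that $\omega'/\omega$ is an $n$-th power. We set
\begin{equation}\label{def}
\eps_z(V^+-V^-,\omega)=e(D,\F,\omega').
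\end{equation}

\begin{prop}\label{welldef} The right hand side of (\ref{def}) is independent of all choices, and it defines a homomorphism $\eps_z(-,\omega):R^0(G_z)\to\Gc$. This rule satisfies $(i)$, $(ii)$ and $(iv)$--$(vii)$ of Theorem \ref{main1}.
\end{prop}

Let $(X_j,\F_j,\omega_j)$, for $j=1,2$, be two choices made with the same integer $n$. Let $W$ be the inner component of $X_1^{\an}\setminus\{z\}$. Applying \ref{gluing} once with each cap, we get
$$
e(D_1,\F_1,\omega_1)=\delta(W,\F_1,\omega_1)=e(D_2,\F_2,\omega_2).
$$
A choice which is valid for a multiple of $n$ is valid for $n$, so that two arbitrary choices can be compared through a common multiple. This proves the independence, together with $(ii)$.

The rule is multiplicative in direct sums, and it is trivial if $V^+\cong V^-$. By \ref{stable}, it thus defines a homomorphism on the classes of rank $0$ in the Grothendieck group for direct sums. Let $0\to V'\to V\to V''\to0$ be exact. We must check that $V-(V'\oplus V'')$ has a trivial factor. By \ref{stable}, we may assume that the sequence is elementary. It then extends to the model by \ref{extension}, and (\ref{cap}) is multiplicative in short exact sequences. This proves $(i)$.

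For $(iv)$, choose $h:X'\to X$ as in \ref{models}, and an extension $\F$ of $V$ to $X'$. Then $h_*\F$ extends $\Ind V$, which is again a difference of elementary representations. We have $e(D,h_*\F,\omega')=e(D',\F,h^*\omega')$ by \ref{algebraic}$(b)$, hence $(iv)$.

For $(v)$, let $f'$ be a rational function close enough to $f$ at $z$. By \ref{algebraic}$(a)$,
$$
\eps_z(V,f\omega)\,\eps_z(V,\omega)^{-1}=\prod_{x\in D}\langle\det\F,f'\rangle_x.
$$
Every character of $G_z$ is basic, and $\det\F$ extends $\det V$. So the right hand side is also the corresponding quotient for $\det V-1$. It therefore depends only on $\det V$ and $f$. It is visibly bimultiplicative, with values in $\Xc(K)$.

Assertion $(vi)$ holds because all the constructions commute with extension of coefficients. Finally, for $\Lambda=\Fl$, Proposition \ref{honest} shows that $e(D,\F,\omega')$ and $e(D,\det\F-1,\omega')$ agree modulo $\Xc(K)$. The latter is $\eps_z(\det V-1,\omega)$, which is trivial if $\det V=1$. This proves $(vii)$.

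\section{The product formula}\label{S6}

\begin{teo}\label{borderedformula} For every bordered datum $(W,S,\F,\omega)$, we have
$$
\eps(W\setminus S,\F)=\prod_{x\in S}\eps_x(\F_x,\omega)\prod_{z\in\partial W}\eps_z(\F_z,\omega).
$$
\end{teo}

If the germs of $\F^\pm$ along $\partial W$ are elementary, this follows from \ref{gluing} and (\ref{def}). In general, after shrinking the neighbourhood of $\overline{W}$, the sheaves $\F^\pm$ are trivialized by a torsor under a finite group $\Gamma$, which extends over $S$ to a finite cover. Let $H$ be a good subgroup of $\Gamma$, and let $M$ be a representation of $H$. Let $h:W_H\to W$ be the normalized quotient of this cover by $H$. Then $(W_H,h^{-1}(S),h^*\F\otimes M,h^*\omega)$ is a bordered datum. Its monodromy factors through $H$, so its germs along $\partial W_H$ are elementary by \ref{devissage}. Thus the formula holds for this datum.

By the induction formulas \ref{algebraic}$(b)$ and \ref{main1}$(iv)$, the formula then holds on $W$ for
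$$
h_*(h^*\F\otimes M)=\F\otimes\Ind_H^\Gamma M.
$$
It therefore holds for $\F\otimes A$ and $\F\otimes B$, with $A$ and $B$ as in (\ref{AB}), and hence for $\F$.

\subsection{\label{proof1}} Let us complete the proof of Theorem \ref{main1}. For $(iii)$, apply \ref{borderedformula} to the inner component of $X^{\an}\setminus\{z\}$, and divide by the formula \ref{algebraic}$(d)$ for $X$. The other properties were proved in \ref{welldef}. Uniqueness holds because $(ii)$ and $(iii)$ force (\ref{def}), and because every element of $R^0(G_z)$ is a difference of elementary representations, by \ref{stable}.

\subsection{\label{proof2}} Let us prove Theorem \ref{main2}. Choose a circle $z_e$ on the skeleton of each $A_e$. Let $W$ be the open subset obtained by removing from $U$ these points and everything beyond them. These subsets are relatively compact and exhaust $U$.

If $W\subset W'$ are two of them, then $A=W'\setminus W$ is geometrically a disjoint union of half-open annuli. We have $H^0_c(A_C,\F)=0$, since no component is compact. We also have $H^2_c(A_C,\F)=0$. Indeed, a half-open annulus is the complement of one open annulus in another, and their groups $H^2_c$ are modules of coinvariants, so the first surjects onto the second. We obtain an exact sequence, with coefficients in $\F$,
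\begin{equation}\label{sequence}
0\to H^1_c(W_C)\to H^1_c(W'_C)\to H^1_c(A_C)\to H^2_c(W_C)\to H^2_c(W'_C)\to0.
\end{equation}

The modules $H^1_c(W_C)$ increase with $W$, and their union is the finitely generated module $H^1_c(U_C,\F)$. So they are eventually constant. The modules $H^2_c(W_C)$ have finite length and surjective transition maps, so they are eventually constant too. Hence $R\Gamma_c(W_C,\F)\to R\Gamma_c(U_C,\F)$ is an isomorphism for $W$ large, and its target is perfect. The same holds for the constant sheaf. For $W$ large, Theorem \ref{borderedformula} now gives
$$
\eps(U,\F)\,\eps(U,\Lambda)^{-r}=\prod_e\eps_{z_e}(\F_{z_e}-\Lambda^r,\omega).
$$
The left hand side does not depend on the $z_e$. Moving one circle at a time shows that each factor is eventually constant, and Theorem \ref{main2} follows.

\subsection{\label{proof3}} Suppose that an end $e$ is a puncture $x$, at which $\F$ is regular and $\omega$ is meromorphic. We then have
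$$
\eps_e(\F,\omega)=\eps_x(\F_x-\Lambda^r,\omega).
$$
Indeed, we may use the model $\Pl_{K(x)}$, whose cap $D$ is a small closed disc around $0$, and the extension $\widetilde{\F}_x$. By \ref{main1}$(v)$ we may replace $\omega$ by its leading term, since their quotient is an $n$-th power on a small disc, for any given $n$. It remains to see that $R\Gamma_c((D\setminus\{0\})_C,\widetilde{\F}_x)=0$. By d\'evissage, this reduces to Kummer sheaves of order prime to $\ell$. By a Kummer cover, it reduces further to the constant sheaf, for which it is clear.

Corollary \ref{milnor} follows. By the semistable reduction theorem, the Milnor fibre is of finite type, and its ends are the punctures $x$ and the branches $b$. Its complement in $U^{\an}$ is a compact domain with finitely many rigid points removed, so $H^1_c(M_C,\F)$ is finitely generated.

\subsection{} We finally compare our factors with those of characteristic $p$. Assume (A), let $k$ be the residue field of $K$, and take $\Lambda=\Fl$. Let $V$ be a virtual representation of rank $0$ of the Galois group of $k((t))$, and let $\F_0$ be its Gabber-Katz extension to $\mathbb{G}_{m,k}$. Guignard's factor \cite{Gu}, for the additive character whose Artin-Schreier sheaf is $\Lc_0^{-1}$, is
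$$
\eps^{\mathrm{Gu}}(V,dt)=\det R\Gamma_c(\mathbb{G}_{m,\overline{k}},\F_0\otimes\Lc_0)^{-1}.
$$
The sheaf $\F_0$ lifts to a virtual local system $\F$ on a neighbourhood of the affinoid $T=\{|t|=1\}$. For $r<1$ outside $p^{\Q}$, let $z_r$ be the circle $|t|=r$, with inner branch $|t|>r$.

\begin{prop}\label{reduction} For $r$ close enough to $1$, the character $\eps_{z_r}(\F_{z_r},dt)$ is the inflation of $\eps^{\mathrm{Gu}}(V,dt)$ to $G_K$.
\end{prop}

Let $W=\{r<|t|<R\}$, with $R>1$ outside $p^{\Q}$. As $W$ shrinks to $T$, the cohomology with compact support of a local system becomes constant by (\ref{sequence}), since $H^1_c$ decreases and $H^2_c$ has bounded dimension. By local acyclicity \cite{Be94}, the cohomology of $T_C$ with coefficients in a lifted local system is that of $\mathbb{G}_{m,\overline{k}}$. Poincar\'e duality then gives $\eps(W,\F\otimes\Lc)=\eps^{\mathrm{Gu}}(V,dt)$ for $W$ small.

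Since $\F_0$ is tame at infinity, $\F$ agrees on $\{1<|t|\leq R\}$, for $R$ close to $1$, with some $\widetilde{V}'$ whose geometric monodromy has order prime to $p$. Since $\Lc$ is trivial near $z_r$, Theorem \ref{borderedformula} gives
$$
\eps^{\mathrm{Gu}}(V,dt)=\eps_{z_r}(\F_{z_r},dt)\,\eps_{z_R}(\widetilde{V}'\otimes\Lc,dt).
$$
By (\ref{scaling}), Lemma \ref{vanish} applies to $\widetilde{V}'$ on $\{|t|\geq R\}$, with $\rho=1$. Hence
$$
\eps(\{0<|t|<R\},\widetilde{V}'\otimes\Lc)=\eps(\Gm,\widetilde{V}'\otimes\Lc)=\eps_0(V',dt).
$$
Theorem \ref{borderedformula}, applied to the disc $|t|<R$ with $S=\{0\}$, now shows that $\eps_{z_R}(\widetilde{V}'\otimes\Lc,dt)=1$. This proves the proposition.

\end{document}
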